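\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lm}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{ft}[thm]{Fact}
\theoremstyle{remark}
\newtheorem{rk}[thm]{Remark}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{eg}[thm]{Example}
\newtheorem{set}[thm]{Setting}

\def\C{\mathbb{C}}
\def\F{\mathbb{F}}
\def\Fb{\bar{\mathbb{F}}_p}
\def\Q{\mathbb{Q}}
\def\Z{\mathbb{Z}}
\def\bP{\mathbf{P}}
\def\GL{\mathrm{GL}}
\def\SL{\mathrm{SL}}
\def\SU{\mathrm{SU}}
\def\Sp{\mathrm{Sp}}
\def\PSp{\mathrm{PSp}}
\DeclareMathOperator{\MC}{MC}
\DeclareMathOperator{\rank}{rank}

\title{Symplectic Galois groups of small rank over large finite fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $q$ be a power of an odd prime $p$. Let $m\ge3$ be an integer prime to $p$ with $\F_q\subset\F_p(\zeta_m+\zeta_m^{-1})$. We prove that $\Sp_{2n}(q)$ is the Galois group of a regular extension of $\Q(t)$ for every $n\ge m^C$, where $C$ is an absolute constant.

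For fixed $p$, this covers all $n\ge q^{o(1)}$. Under the generalized Riemann hypothesis, it covers all odd $q$ and all $n\ge(\log q)^{O(1)}$. The range known before, for the quotient $\PSp_{2n}(q)$, is $n>q$ (Thompson--V\"olklein, Dettweiler--Reiter).
\end{abstract}

\section{Introduction}
\subsection{Background}
A finite group is \emph{regular over $\Q$} if it is the Galois group of an extension of $\Q(t)$ in which $\Q$ is algebraically closed. By Hilbert's irreducibility theorem, it is then a Galois group over every number field. The regular inverse Galois problem asks whether all finite groups are regular over $\Q$. It is open for most groups of Lie type over non-prime fields.

The theorems that apply to classical groups over a general field $\F_q$ require the rank to be large compared with $q$. V\"olklein \cite{Vol92} obtains such a theorem for $\GL_n(q)$. By the work of Thompson and V\"olklein \cite{TV98} and of Dettweiler and Reiter \cite{DR00}, the simple group $\PSp_{2n}(q)$ is regular over $\Q$ when $q$ is odd and $n>q$. More recently, Dettweiler and Reiter \cite{DR23} treat $\SL_n(q)$ for odd $q>3$ and $n>8\varphi(q-1)+11$.

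Dettweiler and Wewers point out in the introduction of \cite{DW06} that groups of small rank are much harder to realize. The results below the above bounds concern special fields. Examples are $\mathrm{PSL}_2(p^2)$ under congruence conditions on $p$ (\cite{DW06}), orthogonal groups over prime fields (\cite{Zyw14}), and groups of type $A$ under congruence conditions on the characteristic and the rank (\cite{Nes26}).

Automorphic forms realize one of $\PSp_{2n}(p^f)$ and $\mathrm{PGSp}_{2n}(p^f)$ over $\Q$ in every rank, either for given $p$ and infinitely many $f$ (\cite{KLS08}), or for given $f$ and a positive density of primes $p$ (\cite{ADSW15}). These methods do not prescribe the field, and they do not give regular extensions.

\subsection{Coefficient fields and branch points}
The bounds above have a common origin. One starts from a local system of small rank whose local monodromy involves a root of unity generating $\F_q$. If the local system is defined over $\Q$, then all the Galois conjugates of this root of unity occur, at distinct branch points. Their number can be comparable to $q$, and each of them contributes to the rank of Katz's middle convolution \cite{Kat96}.

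We use instead a root of unity $\zeta_m$ such that $\F_p(\zeta_m+\zeta_m^{-1})$ merely \emph{contains} $\F_q$. Its order can be far smaller than $q$. Induction from $\Z/m$ to a group $\Z/m\rtimes H$ cuts the field of traces down to $\F_q$. This creates two difficulties. The local monodromy no longer provides transvections, and the ranks reached by convolution are confined to arithmetic progressions depending on $|H|$. The first difficulty is handled by a theorem of Guralnick and Saxl \cite{GS03}. For the second, we alternate convolutions with exterior squares. Removing the trivial constituents of an exterior square breaks the divisibility.

\subsection{Statements}
\begin{set}\label{set:q}
Let $p$ be an odd prime, and let $q=p^f$. For an integer $m$ prime to $p$, let $\zeta_m\in\Fb$ be a primitive $m$-th root of unity. Let $m(q)$ be the least integer $m\ge3$ prime to $p$ with $\F_q\subset\F_p(\zeta_m+\zeta_m^{-1})$. This inclusion means that $f$ divides the order of $p$ in $(\Z/m)^{\times}/\{\pm1\}$.
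\end{set}

\begin{thm}[Theorem \ref{thm:sheaf}]\label{thm:main}
There is an absolute constant $C$ such that, for every odd prime power $q$ and every integer $n\ge m(q)^C$, the groups $\Sp_{2n}(q)$ and $\PSp_{2n}(q)$ are regular over $\Q$.
\end{thm}

Lemma \ref{lm:modulus} bounds $m(q)$ and gives the following consequences.

\begin{cor}\label{cor:main}
Let $\epsilon>0$. The groups $\Sp_{2n}(q)$ and $\PSp_{2n}(q)$ are regular over $\Q$ in each of the following cases.
\begin{enumerate}
\item The prime $p$ is fixed, $f\ge f_0(p,\epsilon)$, and $n\ge q^{\epsilon}$.
\item The exponent $f$ is fixed, $n\ge n_0(f,\epsilon)$, and $p$ lies outside a set of primes of density less than $\epsilon$. This set does not depend on $n$.
\item\label{it:GRH} The Riemann hypothesis holds for Dedekind zeta functions (GRH), $q$ is any odd prime power, and $n\ge(\log q)^{C'}$. Here $C'$ is an absolute constant.
\end{enumerate}
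\end{cor}

\begin{rk}
\begin{enumerate}
\item Only Part \ref{it:GRH} of Corollary \ref{cor:main} is conditional. For many $q$, its conclusion can be checked directly. If $q=3^f$ with $f$ a power of $2$, then $m(q)\le4f$. So the condition $n>3^f$ is replaced by $n\ge(4f)^C$.
\item We do not optimize $C$. The proof gives the range $n\ge c\cdot m(q)^{972}$ with $c$ absolute, so for small $q$ the earlier bound is better. Characteristic $2$ is not treated.
\end{enumerate}
\end{rk}

Theorem \ref{thm:main} results from four applications of one statement, Theorem \ref{thm:rank}. It turns a self-dual irreducible sheaf on an open subset of $\bP^1_{\Q}$ into sheaves with big monodromy, of every large rank in an explicit arithmetic progression.

Combining middle convolutions with tensor products to realize classical groups is the method of \cite{DR00,Det08,DR23}. Big monodromy modulo $p$ for families of quadratic twists is studied by Hall \cite{Hal08}, and is applied to the inverse Galois problem in \cite{Zyw14}.

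\subsection*{Notation and conventions}
We work in Setting \ref{set:q}. For an automorphism $g$ of a finite dimensional vector space, its \emph{drop} is $\delta(g)=\rank(g-1)$. One has $\delta(gh)\le\delta(g)+\delta(h)$, and hence $\delta(ghg^{-1}h^{-1})\le2\delta(g)$. For a nondegenerate quadratic space $V$, the derived group of $\mathrm{O}(V)$ is denoted by $\Omega(V)$. Branch points are counted over $\C$.

\section{Recollections on sheaves over the line}
The material of this section is known.

\subsection{Basics}
A \emph{sheaf} means a lisse \'etale $\F_q$-sheaf $W$ on a dense open subset $U\subset\bP^1_{\Q}$, with $U$ taken as large as possible. The points of $\bP^1(\C)\setminus U(\C)$ are its \emph{singular points}. Its \emph{geometric monodromy group} $G(W)$ is the image of $\pi_1(U(\C))$ acting on a stalk.

Let $c(W)$ be the sum of the drops of the local monodromies at the singular points. The \emph{size} $|W|$ is the maximum of the rank and the number of singular points. A \emph{unipotent point of drop $\delta$} is a point of $\bP^1(\Q)$ at which the local monodromy is unipotent of drop $\delta$. We allow $\delta=0$. For $g\in\Q(t)^{\times}$, let $L_g$ be the rank one sheaf defined by $\sqrt{g}$.

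\begin{df}\label{df:adm}
A sheaf $W$ of rank at least $2$ is \emph{admissible of weight $w$} if
\begin{enumerate}
\item the group $G(W)$ is absolutely irreducible;
\item the traces of the elements of $G(W)$ generate the field $\F_q$;
\item there is a perfect pairing $W\otimes W\to\F_q(-w)$ over $U$, which is symmetric or alternating.
\end{enumerate}
Accordingly, the \emph{type} of $W$ is orthogonal or symplectic. An admissible sheaf with stalk $V$ is \emph{big} if $G(W)$ contains $\Omega(V)$ in the first case, and $\Sp(V)$ in the second.
\end{df}

\begin{ft}[{\cite[Ch.~9]{Isa76}}]\label{ft:trace}
Let $\rho$ be an irreducible representation of a finite group over $\Fb$, and let $k$ be the field generated by its traces. Then $\rho$ has a model over $k$, unique up to isomorphism. An automorphism $\tau$ of $\Fb$ is trivial on $k$ if and only if $\rho^{\tau}\cong\rho$.
\end{ft}

\begin{lm}\label{lm:operations}
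Let $W$ be an admissible sheaf of weight $w$.
\begin{enumerate}
\item\label{it:twist} For every $g\in\Q(t)^{\times}$, the sheaf $W\otimes L_g$ is admissible, of the same weight and type.
\item\label{it:pull} Let $\phi:\bP^1_{\Q}\to\bP^1_{\Q}$ be finite, and unramified over the singular points of $W$. Then $\phi^*W$ is admissible, of the same weight and type, and $c(\phi^*W)=\deg(\phi)\,c(W)$.
\item\label{it:tensor} Let $W'$ be a sheaf of rank $2$ with determinant $\F_q(-w')$. Assume that $G(W')$ is absolutely irreducible, and that $W$ and $W'$ have no common singular point. Then $W\otimes W'$ is admissible of weight $w+w'$, and its type is opposite to that of $W$.
\end{enumerate}
\end{lm}
\begin{proof}
In Part \ref{it:twist}, the monodromy operators change only by signs. For the other parts, note that two connected Galois covers of $\bP^1_{\C}$ with disjoint branch loci are linearly disjoint, because a common subcover is unramified.

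In Part \ref{it:pull}, this gives $G(\phi^*W)=G(W)$. In Part \ref{it:tensor}, it gives $G(W\oplus W')=G(W)\times G(W')$. So $G(W\otimes W')$ is absolutely irreducible, and it contains an element of trace $2\operatorname{tr}(g)$ for every $g\in G(W)$. The determinant is an alternating pairing on $W'$.
\end{proof}

\subsection{Middle convolution}
Let $W$ be a sheaf of rank $r\ge2$ in the variable $x$, with $G(W)$ absolutely irreducible. Assume that $\infty$ is not singular. Let $x_1,\dots,x_s$ be the singular points, with local monodromies $A_1,\dots,A_s$. For $t\notin\{x_1,\dots,x_s,\infty\}$, consider the parabolic cohomology
\[
H^1\bigl(\bP^1_{\C},\,j_*(W\otimes L_{t-x})\bigr),
\]
where $j$ is the inclusion of the open subset on which $W\otimes L_{t-x}$ is lisse. By \cite[Sec.~3]{DW06}, these spaces are the stalks of a sheaf $\MC(W)$ defined over $\Q$. It is Katz's middle convolution with parameter $-1$. Its geometric monodromy is computed by the matrix construction of \cite{DR00}, which is valid over every field.

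\begin{ft}[{\cite[Secs.~2--4]{DR00}; see also \cite{Kat96,Det08}}]\label{ft:MC}
\hfill
\begin{enumerate}
\item The rank of $\MC(W)$ is $c(W)$, and $G(\MC(W))$ is absolutely irreducible.
\item\label{it:inverse} The geometric monodromy representations of $W$ and $\MC(W)$ determine each other up to isomorphism. This correspondence commutes with automorphisms of $\F_q$.
\item\label{it:local} The group $G(\MC(W))$ is generated by local monodromies $B_1,\dots,B_s$ at $x_1,\dots,x_s$, which satisfy
\[
\delta(B_i)=\delta(A_i),\qquad \delta(-B_1\cdots B_s)\le r.
\]
If $A_i=-1$, then $(B_i-1)^2=0$.
\end{enumerate}
\end{ft}

\begin{lm}\label{lm:MCadm}
If moreover $W$ is admissible of weight $w$, then $\MC(W)$ is admissible of weight $w+1$ and of the opposite type.
\end{lm}
\begin{proof}
By Facts \ref{ft:trace} and \ref{ft:MC} \ref{it:inverse}, the two geometric monodromy groups have the same field of traces. By Poincar\'e duality, the cup product on parabolic cohomology is a perfect pairing with values in $\F_q(-w-1)$. The cup product in degree one reverses the symmetry.
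\end{proof}

\section{Linear groups with generators of small drop}
\subsection{A recognition criterion}
Let $V$ be a vector space over $\Fb$. An irreducible subgroup of $\GL(V)$ is \emph{primitive} if it does not permute the summands of a nontrivial direct sum decomposition of $V$. We call it \emph{tensor-indecomposable} if it preserves no decomposition $V=V_1\otimes\dots\otimes V_k$ with $k\ge2$ and all $\dim V_i\ge2$, even up to permutation of the factors. We need the following special case of a theorem of Guralnick and Saxl, which rests on the classification of finite simple groups.

\begin{ft}[{\cite[Thm.~7.1]{GS03}}]\label{ft:GS}
Let $D>10$. Let $G\subset\GL_D(\Fb)$ be finite, primitive and tensor-indecomposable, with an irreducible quasisimple normal subgroup $S$. Assume that $G$ contains an element $g$ with $0<\delta(g)<\sqrt{D}/2$. Then one of the following holds.
\begin{enumerate}
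\item The group $S$ is conjugate to one of $\SL_D(q')$, $\SU_D(q')$, $\Sp_D(q')$ and $\Omega_D^{\varepsilon}(q')$, where $q'$ is a power of $p$.
\item The group $S$ is an alternating group acting on the nontrivial composition factor of its permutation module.
\end{enumerate}
\end{ft}

\begin{lm}\label{lm:recognition}
Let $V$ be an $\F_q$-vector space of dimension $D$ with a nondegenerate symmetric or alternating form. Let $G$ be an absolutely irreducible group of isometries whose traces generate $\F_q$. Let $r\ge1$ be an integer with $D>16r^2$. Assume that $G$ has generators $B_1,\dots,B_s$ with
\[
\delta(B_i)\le r,\qquad\sum_{i=1}^s\delta(B_i)=D,\qquad\delta(-B_1\cdots B_s)\le r.
\]
Assume also that one of them, denoted by $u$, satisfies $u\ne1$ and $(u-1)^2=0$. Then $G$ contains $\Omega(V)$ or $\Sp(V)$, according to the form.
\end{lm}
\begin{proof}
Set $\bar V=V\otimes\Fb$. Let $Z$ be the group of scalars in $G$.
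\begin{enumerate}
\item\label{it:prim} We prove that $G$ is primitive. Suppose that it permutes $k\ge2$ summands of $\bar V$. The action is transitive, so they have a common dimension $b=D/k$. If $g\in G$ has $z(g)$ cycles on the set of summands, then
\[
\delta(\pm g)\ge b\,(k-z(g)).
\]
Some $B_i$ moves a summand, so $b\le r$. Set $B_0=(B_1\cdots B_s)^{-1}$. The Riemann--Hurwitz formula gives $\sum_{i=0}^s(k-z(B_i))\ge2k-2$. Hence
\[
D+r\ge2D-2b\ge2D-2r,
\]
which contradicts $D>16r^2$.

\item\label{it:indec} We prove that $G$ is tensor-indecomposable. Suppose that it preserves a tensor decomposition up to permutation. Write it as $\bar V=V_1\otimes V'$, where $V_1$ is a factor of least dimension. Then $\dim V'\ge\sqrt{D}>2r$.

Let $y\in\GL(V_1)$ be non-scalar and $y'\in\GL(V')$. Choose $v\in V_1$ that is not an eigenvector of $y$. Then $y\otimes y'-1$ is injective on $v\otimes V'$, so
\begin{equation}\label{eq:tensor}
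\delta(y\otimes y')>2r.
\end{equation}
If $B_i$ moved the factor $V_1$, then its commutator with $y\otimes1$ would have the form $y^{-1}\otimes y'$ and drop at most $2r$. This contradicts \eqref{eq:tensor}. So $B_i=y_i\otimes y_i'$, and $y_i$ is scalar by \eqref{eq:tensor}. As this holds for all $i$, the group $G$ is reducible, a contradiction.

\item\label{it:abelian} We prove that $G/Z$ has no nontrivial abelian normal subgroup $R/Z$. By Part \ref{it:prim} and Clifford's theorem, abelian normal subgroups of $G$ are scalar. So the center of $R$ is $Z$. Then every $x\in R\setminus Z$ is conjugate to $cx$ for some scalar $c\ne1$, which implies $\delta(x)\ge D/2$. This inequality also holds for $x\in Z\setminus\{1\}$.

For $x\in R$, the commutator of $B_i$ and $x$ lies in $R$ and has drop at most $2r<D/2$. It is therefore trivial. Thus $R$ is central in $G$, and $R=Z$.

\item By Part \ref{it:abelian}, $G$ has at least one component, that is, a quasisimple subnormal subgroup. Let $S_1,\dots,S_k$ be the components. Their central product is normal, so it acts isotypically by Part \ref{it:prim}. Hence $G$ preserves, up to permutation, a decomposition $\bar V=V_1\otimes\dots\otimes V_k\otimes V_0$. Here $V_i$ is a faithful irreducible $S_i$-module for $i\ge1$, and $V_0$ is the multiplicity space. By Part \ref{it:indec}, one has $k=1$ and $\dim V_0=1$. So Fact \ref{ft:GS} applies to $S=S_1$ and $g=u$.

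\item Suppose that $S$ is alternating of degree $a\in\{D+1,D+2\}$. Let $e_1,\dots,e_a$ be the basis of the permutation module. The normalizer of $S$ consists of the scalar multiples of permutations. As $u$ has order $p$, it is a permutation. Its drop on the permutation module is at most $r+2$, so it moves at most $2(r+2)<a$ basis vectors. We may thus assume $ue_1=e_2$, $ue_2=e_3$ and $ue_a=e_a$. Then
\[
(u-1)^2(e_1-e_a)=e_3-2e_2+e_1
\]
is not a multiple of $\sum_ie_i$. It is nonzero in $\bar V$, a contradiction.

\item So $S$ is classical. It preserves a bilinear form, hence in a suitable basis it is $\Sp_D(q')$ or $\Omega_D^{\varepsilon}(q')$. The $\F_{q'}$-span of $S$ is the matrix algebra over $\F_{q'}$, and $G$ normalizes it. By the Skolem--Noether theorem, $B_i=c_iB_i'$ with $c_i\in\Fb^{\times}$ and $B_i'\in\GL_D(q')$.

Now $c_i^{-1}$ is the only eigenvalue of $B_i'$ of multiplicity greater than $D/2$, so $c_i\in\F_{q'}$. Thus $S\subset G\subset\GL_D(q')$. The traces of $S$ generate $\F_{q'}$, so $q'=q$. By the uniqueness in Fact \ref{ft:trace}, and that of the invariant form up to a scalar, $S$ is $\Sp(V)$ or $\Omega(V)$.\qedhere
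\end{enumerate}
\end{proof}

\section{A first admissible sheaf}
\subsection{Metabelian covers}
Lemmas \ref{lm:cyclic} and \ref{lm:wreath} are classical constructions (see \cite{MM18}). We include the proofs in order to count the branch points.

\begin{lm}\label{lm:cyclic}
For every $m\ge2$, there is a geometrically connected Galois cover of $\bP^1_{\Q}$ with group $\Z/m$ and at most $m$ branch points. It is totally ramified over each of them, and unramified over $\infty$.
\end{lm}
\begin{proof}
For $m=2$, take $\sqrt{t(t-1)}$. For $m\ge3$, let $\xi=e^{2\pi i/m}$. Let $U\subset\bP^1_{\Q}$ be the complement of the points $\xi^a$ with $a\in(\Z/m)^{\times}$, and let $\gamma_a$ be a loop around $\xi^a$. Since $\sum_aa^{-1}=0$ in $\Z/m$, the rule $\gamma_a\mapsto a^{-1}$ defines a surjection $\pi_1(U_{\bar\Q})\to\Z/m$.

A Galois automorphism with cyclotomic character $c$ sends $\gamma_a$ to a conjugate of $\gamma_{ac}^c$. So this surjection is Galois invariant. Using a rational point of $U$, it extends to $\pi_1(U)$.
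\end{proof}

\begin{lm}\label{lm:wreath}
Let $m\ge2$. Let $H$ be an abelian group of order $d\ge2$, generated by two elements and acting on $\Z/m$. Then $\Z/m\rtimes H$ is the group of a geometrically connected Galois cover of $\bP^1_{\Q}$ with at most $2d+2md^2$ branch points.
\end{lm}
\begin{proof}
Take the fiber product of at most two covers from Lemma \ref{lm:cyclic}, translated to have disjoint branch loci. This gives a geometrically connected Galois cover $\pi:Y\to\bP^1_{\Q}$ with group $H$ and at most $2d$ branch points. Its genus $g$ satisfies $2g-2\le2d^2-4d$. So the divisor $\Delta=2d\,\pi^*(\infty)$, of degree $2d^2$, is very ample. Hence $H$ acts faithfully on $H^0(Y,\mathcal{O}(\Delta))$. Choose a function $y$ in this $\Q$-vector space with trivial stabilizer. Its degree is at most $2d^2$.

For $h\ne h'$ in $H$, the function $y\circ h-y\circ h'$ is nonzero and has trace zero over $\Q(t)$, so it is not constant. Let $B$ be the branch locus of the $\Z/m$-cover in Lemma \ref{lm:cyclic}. For all but finitely many $a\in\Q$, the fibers
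\[
(y\circ h)^{-1}(b+a),\qquad(h,b)\in H\times B,
\]
are then reduced and pairwise disjoint. Fix such an $a$, and pull back the $\Z/m$-cover along $y-a$.

Each of the $d$ translates of this pullback under $H$ is totally ramified at a point where the others are unramified. So their compositum is geometrically connected, of degree $m^d$ over $Y$. It is Galois over $\bP^1_{\Q}$, and its group embeds in the wreath product $\Z/m\wr H$. By comparing orders, the two groups are equal. There are at most $2d+m\deg(y)$ branch points. Finally, the map $(a_h)_h\mapsto\sum_hh\cdot a_h$ induces a surjection $\Z/m\wr H\to\Z/m\rtimes H$.
\end{proof}

\begin{lm}\label{lm:seed}
Let $m=m(q)$. There is an orthogonal admissible sheaf $W_0$ of rank $d<m$ with $|W_0|\le2m^3$.
\end{lm}
\begin{proof}
Let $H\subset(\Z/m)^{\times}$ be the subgroup generated by $-1$ and $q$, and set $d=|H|$. Then $2\le d<m$. Since $f$ divides the order of $p$ in $(\Z/m)^{\times}/\{\pm1\}$, one has
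\begin{equation}\label{eq:H}
p^i\in H\iff f\mid i.
\end{equation}
Let $\chi:\Z/m\to\Fb^{\times}$ be a faithful character. Let $\rho$ be the induced representation of $\Z/m\rtimes H$. It has a basis $(e_h)_{h\in H}$ permuted simply transitively by $H$, such that $\Z/m$ acts on $e_h$ through $\chi^h$. These characters are distinct and $p\nmid m$, so $\rho$ is irreducible.

The twist of $\rho$ by $x\mapsto x^{p^i}$ is induced from $\chi^{p^i}$. It is isomorphic to $\rho$ exactly when $p^i\in H$. By \eqref{eq:H} and Fact \ref{ft:trace}, the traces of $\rho$ generate $\F_q$, and $\rho$ has a model over $\F_q$.

Set $\langle e_h,e_{h'}\rangle=1$ if $h'=-h$, and $\langle e_h,e_{h'}\rangle=0$ otherwise. This is an invariant perfect symmetric pairing. The formation of invariant pairings commutes with extension of scalars, so the model over $\F_q$ also has one. Let $W_0$ be the sheaf attached to this model and to the cover of Lemma \ref{lm:wreath}. It has at most $2d+2md^2\le2m^3$ singular points.
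\end{proof}

\begin{eg}\label{eg:two}
We shall apply Lemma \ref{lm:operations} \ref{it:tensor} to two sheaves of rank $2$. Their sizes are bounded independently of $q$.
\begin{enumerate}
\item The quaternion group $Q_8$ is a quotient of $\Z/4\rtimes\Z/4$, and it embeds as an absolutely irreducible subgroup of $\SL_2(p)$. By Lemma \ref{lm:wreath}, there is a sheaf $Q$ of rank $2$ with trivial determinant and $G(Q)=Q_8$.
\item Let $E$ be the first cohomology, with coefficients in $\F_q$, of the Legendre family $y^2=x(x-1)(x-t)$. Its determinant is $\F_q(-1)$, and $G(E)=\SL_2(p)$. The point $t=0$ is unipotent of drop $1$.
\end{enumerate}
\end{eg}

\subsection{Size of the modulus}
\begin{ft}\label{ft:primes}
\hfill
\begin{enumerate}
\item\label{it:Stewart} \textup{(\cite{Ste13})} Fix an integer $a\ge2$. For every sufficiently large prime $\ell$, one has
\[
v_{\ell}(a^{\ell-1}-1)<\ell\,\exp\Bigl(-\frac{\log\ell}{52\log\log\ell}\Bigr)\log a.
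\]
\item\label{it:Fogels} \textup{(\cite{Fog62})} For every number field $K$, there is a constant $c$ with the following property: For every ideal $\mathfrak{f}$ of norm at least $2$, every ray class modulo $\mathfrak{f}$ contains a prime ideal of norm at most $(N\mathfrak{f})^c$.
\item\label{it:LO} \textup{(\cite{LO77})} Assume GRH. Let $L\ne\Q$ be a Galois number field of discriminant $d_L$. Every conjugacy class of $\mathrm{Gal}(L/\Q)$ is the Frobenius class of an unramified prime of size $O((\log|d_L|)^3)$.
\end{enumerate}
\end{ft}

\begin{lm}\label{lm:modulus}
\hfill
\begin{enumerate}
\item For fixed $p$, one has $m(q)=q^{o(1)}$ as $f\to\infty$.
\item For every $f$ and every $\epsilon>0$, the integer $m(p^f)$ is bounded as $p$ ranges outside a set of primes of density less than $\epsilon$.
\item Under GRH, one has $m(q)=O((\log q)^9)$, with an absolute implied constant.
\end{enumerate}
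\end{lm}
\begin{proof}
If $2f$ divides the order of $p$ in $(\Z/m)^{\times}$, then $m(q)\le m$. In each case we find such an $m$.
\begin{enumerate}
\item Let $\ell$ be a prime factor of $2f$, and set $a=v_{\ell}(2f)$. We construct an integer $m_{\ell}$ prime to $p$, modulo which the order of $p$ is divisible by $\ell^a$.

If $\ell\ne p$, set $b_{\ell}=v_{\ell}(p^{2(\ell-1)}-1)$ and $m_{\ell}=\ell^{a+b_{\ell}}$. Then $p^{2(\ell-1)}$ has order $\ell^a$ modulo $m_{\ell}$. For odd $\ell$, one has $b_{\ell}=v_{\ell}(p^{\ell-1}-1)$. By Fact \ref{ft:primes} \ref{it:Stewart}, $b_{\ell}\log\ell=o(\ell)$ as $\ell\to\infty$.

If $\ell=p$, set $K=\Q(\mu_p)$. The extension $K(\mu_{p^a},p^{1/p})/K$ is abelian, of conductor dividing $p^{a+O_p(1)}$. As $p$ is odd, $p^{1/p}$ is not in the abelian field $\Q(\mu_{p^a})$. By Fact \ref{ft:primes} \ref{it:Fogels}, there is a prime $\mathfrak{l}\nmid p$ of $K$ of norm $f^{O_p(1)}$, whose Frobenius fixes $\mu_{p^a}$ and moves $p^{1/p}$. Thus $p^a$ divides $N\mathfrak{l}-1$, and $p$ is not a $p$-th power modulo $\mathfrak{l}$. So $p^a$ divides the order of $p$ modulo $\mathfrak{l}$. Let $m_p$ be the rational prime below $\mathfrak{l}$.

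Take $m=\prod_{\ell\mid2f}m_{\ell}$. Since $\sum_{\ell\mid2f}\ell\le2f$, one gets
\[
\log m\le O_p(\log2f)+\sum_{\ell\mid2f,\ \ell\ne p}b_{\ell}\log\ell=o(f).
\]

\item Choose $k$ distinct primes $m_i\equiv1\pmod{2f}$. If $p$ generates the quotient of order $2f$ of $(\Z/m_i)^{\times}$, then $m(q)\le m_i$. By Dirichlet's theorem, the primes $p$ for which this fails for every $i$ have density $(1-\varphi(2f)/2f)^k$. This is less than $\epsilon$ for large $k$.

\item Set $K=\Q(\mu_{4f})$ and $L=K(p^{1/4f})$. For $k>2$, an abelian field contains no $k$-th root of $p$. By Kummer theory, $\mathrm{Gal}(L/K)$ is cyclic of order $4f$ or $2f$. The field $L$ has degree $O(f^2)$ and is unramified outside $2pf$, so $\log|d_L|=O(f^2\log(pf))=O((\log q)^3)$.

By Fact \ref{ft:primes} \ref{it:LO}, there is an unramified prime $m=O((\log q)^9)$ whose Frobenius generates $\mathrm{Gal}(L/K)$. Then $m\equiv1\pmod{4f}$, and $p^{(m-1)/4f}$ has order $[L:K]$ modulo $m$.\qedhere
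\end{enumerate}
\end{proof}

\section{Main results}
\subsection{Big monodromy in prescribed rank}
A unipotent point is called \emph{quadratic} if its local monodromy $u$ satisfies $(u-1)^2=0$.

\begin{thm}\label{thm:rank}
Let $W$ be an admissible sheaf of rank $r$ and weight $w$, with two distinct unipotent points of drops $\delta_1,\delta_2\ge0$. Let $D>8|W|^3$ be a multiple of $\gcd(2r,\delta_1,\delta_2)$. Then there is a big admissible sheaf $W'$ such that
\begin{itemize}
\item it has rank $D$, and $|W'|\le D+1$;
\item it has weight $w+1$, and its type is opposite to that of $W$;
\item it has a quadratic unipotent point of drop $r$.
\end{itemize}
\end{thm}
\begin{proof}
After a change of coordinate over $\Q$, the two unipotent points are $0$ and $\infty$. Choose $4r$ distinct rational numbers $a_1,\dots,a_{2r},b_1,\dots,b_{2r}$. For $\lambda\in\Q^{\times}$, set
\[
\phi(x)=\lambda\prod_{i=1}^{2r}\frac{x-a_i}{x-b_i}.
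\]
The critical values of $\phi$ lie in $\C^{\times}$ and are proportional to $\lambda$. So we can choose $\lambda$ such that neither these values nor $\phi(\infty)=\lambda$ are singular points of $W$. By Lemma \ref{lm:operations} \ref{it:pull}, $\phi^*W$ is admissible with $c(\phi^*W)=2r\,c(W)$. It is lisse at $\infty$. Each $a_i$ is a unipotent point of drop $\delta_1$, and each $b_i$ is one of drop $\delta_2$.

By the divisibility assumption, there are integers $0\le j_1,j_2<2r$ and $l$ with
\[
D=2r\,c(W)+2rl-j_1\delta_1-j_2\delta_2.
\]
Set $k=2l-j_1-j_2$. Then
\begin{equation}\label{eq:rank}
D=2r\,c(W)+j_1(r-\delta_1)+j_2(r-\delta_2)+kr.
\end{equation}
The first three terms on the right add up to at most $2r^2|W|+4r^2<D$. Hence $k\ge1$.

Let $g\in\Q[x]$ be the monic squarefree polynomial whose roots are $a_1,\dots,a_{j_1}$, $b_1,\dots,b_{j_2}$, and $k$ further rational points at which $\phi^*W$ is lisse. Set $W''=\phi^*W\otimes L_g$. It is admissible by Lemma \ref{lm:operations} \ref{it:twist}. It is lisse at $\infty$, because $\deg g=2l$ is even. At every root of $g$, its local monodromy is the negative of a unipotent element, hence of drop $r$. At the last $k$ roots, it equals $-1$. By \eqref{eq:rank}, one has $c(W'')=D$. In particular, $W''$ has at most $D$ singular points.

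Set $W'=\MC(W'')$. By Fact \ref{ft:MC} and Lemma \ref{lm:MCadm}, it is admissible and has the three listed properties. Since $r\ge2$, one has $D>8r^3\ge16r^2$. So the generators in Fact \ref{ft:MC} \ref{it:local} satisfy the hypotheses of Lemma \ref{lm:recognition}, and $W'$ is big.
\end{proof}

Every sheaf has infinitely many unipotent points of drop $0$. Thus one may always take $\delta_1$ or $\delta_2$ to be zero.

\subsection{Exterior squares}
\begin{ft}[{\cite[Sec.~5.4]{KL90}}]\label{ft:wedge}
Let $V$ be an $\F_q$-vector space of dimension $D>10$ with a nondegenerate symmetric or alternating form. Equip $\wedge^2V$ with the induced symmetric form.
\begin{enumerate}
\item In the symmetric case, set $V^{\sharp}=\wedge^2V$.
\item In the alternating case, let $\omega\subset\wedge^2V$ be the line defined by the form, and set $V^{\sharp}=\omega^{\perp}/(\omega\cap\omega^{\perp})$.
\end{enumerate}
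Then $V^{\sharp}$ is an absolutely irreducible module for the corresponding algebraic group, with a nonzero $p$-restricted highest weight. By Steinberg's theorem, it remains absolutely irreducible for $\Omega(V)$, respectively $\Sp(V)$, and its twists by the automorphisms of $\F_q$ are pairwise non-isomorphic.
\end{ft}

\begin{lm}\label{lm:wedge}
Let $W$ be a big admissible sheaf of rank $D>10$ and weight $w$. Assume that it has a quadratic unipotent point of drop $s<D/2$. Then there is an orthogonal admissible sheaf $W^{\sharp}$ of weight $2w$ with $|W^{\sharp}|\le|W|^2$, such that
\begin{itemize}
\item its rank is $D(D-1)/2-e$, where $e=0$ if $W$ is orthogonal, and $e\in\{1,2\}$ if $W$ is symplectic;
\item it has a unipotent point of drop $s(D-s-1)$.
\end{itemize}
\end{lm}
\begin{proof}
Let $V$ be a stalk of $W$. The arithmetic fundamental group acts on $V$ by similitudes. So $V^{\sharp}$ is the stalk of a sheaf $W^{\sharp}$, with a perfect symmetric pairing into $\F_q(-2w)$. It is admissible by Facts \ref{ft:wedge} and \ref{ft:trace}. Only the drop remains to be computed.

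Let $u$ be the local monodromy at the given point, and let $J$ be the unipotent Jordan block of size $2$. As a module under $u$, the space $V$ is the sum of $s$ copies of $J$ and $D-2s$ trivial lines. Then $\wedge^2V$ is the sum of $s(s-1)/2$ copies of $J\otimes J$, of $s(D-2s)$ copies of $J$, and of trivial lines. The drop on $J\otimes J$ is $2$. So the drop on $\wedge^2V$ is
\[
s(s-1)+s(D-2s)=s(D-s-1).
\]

In the symplectic case, we check that $\wedge^2V$ is the sum of $V^{\sharp}$ and a trivial module under $u$. This is clear if $\omega$ is not isotropic. Assume that it is. The fixed space of $u$ in $V$ has dimension greater than $D/2$, so it contains vectors $v,v'$ with $\langle v,v'\rangle\ne0$. Then $v\wedge v'$ is not orthogonal to $\omega$. Together with $\omega$, it spans a nondegenerate plane $P$ on which $u$ is trivial. One has $\wedge^2V=P\oplus P^{\perp}$, and $P^{\perp}$ maps isomorphically onto $V^{\sharp}$.
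\end{proof}

\subsection{Realization}
\begin{thm}\label{thm:sheaf}
There is an absolute constant $C$ such that, for every odd prime power $q$ and every integer $n\ge m(q)^C$, there is a big symplectic admissible sheaf of rank $2n$ and even weight.
\end{thm}

Let $W$ be such a sheaf, lisse on $U$ and of weight $2k$. The Tate twist $W(k)$ has a perfect alternating pairing into the constant sheaf $\F_q$. It defines a morphism $\pi_1(U)\to\Sp_{2n}(q)$ whose restriction to the geometric fundamental group is surjective. The corresponding Galois extension of $\Q(t)$ is regular. So Theorem \ref{thm:sheaf} implies Theorem \ref{thm:main}. Together with Lemma \ref{lm:modulus}, it implies Corollary \ref{cor:main}.

The proof reduces the greatest common divisor in Theorem \ref{thm:rank} step by step. A first exterior square removes its odd prime factors. A second one produces a sheaf of odd rank. The sheaves of Example \ref{eg:two} then correct the parity of the weight.

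\begin{proof}
Set $m=m(q)$. All implied constants below are absolute. Let $W_0$ be the orthogonal sheaf of Lemma \ref{lm:seed}, of rank $d$ and size $O(m^3)$.
\begin{enumerate}
\item Set
\[
N=8d\,(d^2+d-2)(d^2+d-4).
\]
This is a positive integer, as $d\ge2$. Let $D_1$ be the least multiple of $N$ exceeding $8|W_0|^3$, so that $D_1=O(m^9)$. Apply Theorem \ref{thm:rank} to $W_0$ with $\delta_1=\delta_2=0$. It gives a big symplectic sheaf $W_1$ of rank $D_1$, with a quadratic unipotent point of drop $d$.

By Lemma \ref{lm:wedge}, the orthogonal sheaf $W_1^{\sharp}$ has size $O(m^{18})$. It has rank $r$ and a unipotent point of drop $\delta$, where
\[
r=\frac{D_1(D_1-1)}{2}-e,\qquad\delta=d\,(D_1-d-1),\qquad e\in\{1,2\}.
\]
One has $r\equiv-e\pmod{N/2}$. So $r$ is divisible neither by $4$ nor by an odd prime factor of $N$.

Suppose that an odd prime $\ell$ divides both $r$ and $\delta$. Then $\ell\nmid d$, so $D_1\equiv d+1\pmod{\ell}$. Hence
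\[
0\equiv2r\equiv d^2+d-2e\pmod{\ell},
\]
and $\ell$ divides $N$, a contradiction. Therefore $\gcd(2r,\delta)$ divides $4$.

\item Let $D_2$ be the least power of $2$ exceeding $8|W_1^{\sharp}|^3$, so that $D_2=O(m^{54})$. Apply Theorem \ref{thm:rank} to $W_1^{\sharp}$ with $(\delta_1,\delta_2)=(\delta,0)$. It gives a symplectic admissible sheaf $W_2$ of rank $D_2$, with a unipotent point of drop $r$. As $4\nmid r$, the integer $\gcd(2D_2,r)$ divides $2$.

\item Let $D_3$ be the least integer exceeding $8|W_2|^3$ with
\[
D_3\equiv2\pmod{4(D_2+1)},
\]
so that $D_3=O(m^{162})$. Apply Theorem \ref{thm:rank} to $W_2$ with $(\delta_1,\delta_2)=(r,0)$. It gives a big orthogonal sheaf $W_3$ of rank $D_3$, with a quadratic unipotent point of drop $D_2$.

By Lemma \ref{lm:wedge}, the orthogonal sheaf $W_3^{\sharp}$ has even weight and size $O(m^{324})$. It has rank $r'$ and a unipotent point $x_1$ of drop $\delta'$, where
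\[
r'=\frac{D_3(D_3-1)}{2},\qquad\delta'=D_2\,(D_3-D_2-1).
\]
One has $r'\equiv1\pmod{2(D_2+1)}$. In particular, $r'$ is odd.

Suppose that a prime $\ell$ divides both $r'$ and $\delta'$. As $\ell$ is odd and $D_2$ is a power of $2$, one has $D_3\equiv D_2+1\pmod{\ell}$. Hence
\[
0\equiv2r'\equiv(D_2+1)D_2\pmod{\ell}.
\]
So $\ell$ divides $D_2+1$, which contradicts the congruence for $r'$. Therefore $\gcd(r',2\delta')=1$.

\item Move the sheaves $E$ and $Q$ of Example \ref{eg:two} by automorphisms of $\bP^1_{\Q}$, so that $W_3^{\sharp}$, $E$ and $Q$ have pairwise disjoint sets of singular points. Let $x_2$ be a unipotent point of drop $1$ of $E$. By two applications of Lemma \ref{lm:operations} \ref{it:tensor}, the sheaf
\[
W_4=W_3^{\sharp}\otimes E\otimes Q
\]
is admissible, orthogonal and of \emph{odd} weight. It has rank $4r'$ and size $O(m^{324})$. The points $x_1$ and $x_2$ are unipotent for $W_4$, of drops $4\delta'$ and $2r'$. Moreover,
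\[
\gcd(8r',4\delta',2r')=2\gcd(r',2\delta')=2.
\]
\end{enumerate}
By Theorem \ref{thm:rank}, for every integer $n>4|W_4|^3$, there is a big symplectic admissible sheaf of rank $2n$ and even weight. Finally, $4|W_4|^3=O(m^{972})$ and $m\ge3$, so $4|W_4|^3<m^C$ for an absolute constant $C$.
\end{proof}

\begin{thebibliography}{ADSW15}
\bibitem[ADSW15]{ADSW15} S.~Arias-de-Reyna, L.~Dieulefait, S.~W.~Shin and G.~Wiese, \emph{Compatible systems of symplectic Galois representations and the inverse Galois problem III}, Math. Ann. 361 (2015), 909--925.
\bibitem[Det08]{Det08} M.~Dettweiler, \emph{On the middle convolution of local systems}, with an appendix by M.~Dettweiler and S.~Reiter, arXiv:0810.3334.
\bibitem[DR00]{DR00} M.~Dettweiler and S.~Reiter, \emph{An algorithm of Katz and its application to the inverse Galois problem}, J. Symbolic Comput. 30 (2000), 761--798.
\bibitem[DR23]{DR23} M.~Dettweiler and S.~Reiter, \emph{On Galois realizations of special linear groups}, arXiv:2309.14115.
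\bibitem[DW06]{DW06} M.~Dettweiler and S.~Wewers, \emph{Variation of local systems and parabolic cohomology}, Israel J. Math. 156 (2006), 157--185.
\bibitem[Fog62]{Fog62} E.~Fogels, \emph{On the distribution of prime ideals}, Acta Arith. 7 (1962), 255--269.
\bibitem[GS03]{GS03} R.~M.~Guralnick and J.~Saxl, \emph{Generation of finite almost simple groups by conjugates}, J. Algebra 268 (2003), 519--571.
\bibitem[Hal08]{Hal08} C.~Hall, \emph{Big symplectic or orthogonal monodromy modulo $\ell$}, Duke Math. J. 141 (2008), 179--203.
\bibitem[Isa76]{Isa76} I.~M.~Isaacs, \emph{Character theory of finite groups}, Academic Press, 1976.
\bibitem[Kat96]{Kat96} N.~M.~Katz, \emph{Rigid local systems}, Ann. of Math. Stud. 139, Princeton University Press, 1996.
\bibitem[KL90]{KL90} P.~Kleidman and M.~Liebeck, \emph{The subgroup structure of the finite classical groups}, London Math. Soc. Lecture Note Ser. 129, Cambridge University Press, 1990.
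\bibitem[KLS08]{KLS08} C.~Khare, M.~Larsen and G.~Savin, \emph{Functoriality and the inverse Galois problem}, Compos. Math. 144 (2008), 541--564.
\bibitem[LO77]{LO77} J.~C.~Lagarias and A.~M.~Odlyzko, \emph{Effective versions of the Chebotarev density theorem}, in Algebraic number fields, Academic Press, 1977, 409--464.
\bibitem[MM18]{MM18} G.~Malle and B.~H.~Matzat, \emph{Inverse Galois theory}, second edition, Springer, 2018.
\bibitem[Nes26]{Nes26} S.~Nesterov, \emph{Simple Lie groups of type $A_n$ as Galois groups over $\Q$}, arXiv:2604.27402.
\bibitem[Ste13]{Ste13} C.~L.~Stewart, \emph{On divisors of Lucas and Lehmer numbers}, Acta Math. 211 (2013), 291--314.
\bibitem[TV98]{TV98} J.~G.~Thompson and H.~V\"olklein, \emph{Symplectic groups as Galois groups}, J. Group Theory 1 (1998), 1--58.
\bibitem[V\"ol92]{Vol92} H.~V\"olklein, \emph{$\GL_n(q)$ as Galois group over the rationals}, Math. Ann. 293 (1992), 163--176.
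\bibitem[Zyw14]{Zyw14} D.~Zywina, \emph{The inverse Galois problem for orthogonal groups}, arXiv:1409.1151.
\end{thebibliography}
\end{document}
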